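\documentclass{amsart}
\usepackage{amsfonts,amssymb}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\id}{id}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemmas}{Lemma}[subsection]
\newtheorem{propositions}[lemmas]{Proposition}
\newtheorem{theorems}[lemmas]{Theorem}
\newtheorem{corollarys}[lemmas]{Corollary}
\theoremstyle{definition}
\newtheorem{definitions}[lemmas]{Definition}
\newtheorem{examples}[lemmas]{Example}
\newtheorem{questions}[lemmas]{Question}

\title[Simplicity of rings of differential operators]
{A short proof of the simplicity of rings of differential operators
in prime characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Differential operators, Strong F-regularity, Finite
F-representation type}
\subjclass{Primary 16S32, 13A35}

\begin{document}

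\begin{abstract}
Smith and Van den Bergh proved that a complete local or graded ring of
characteristic $p>0$ has a simple ring of differential operators if it
is strongly F-regular and has finite F-representation type. We give a
short proof from the definitions. It writes the identity operator
directly as an element of the two-sided ideal generated by any non-zero
function, and uses no structure theory of endomorphism rings. The
argument also removes the grading from their theorem on direct summands
of polynomial rings. Read backwards, it shows that finite
F-representation type is necessary for simplicity.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Differential operators on a smooth irreducible affine variety form a
simple ring. Singularities can destroy this property, as they do for
the cone over a smooth complex cubic curve \cite{BGG}. Levasseur and
Stafford \cite{LS} asked whether it survives for rings of invariants of
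reductive groups in characteristic zero. Smith and Van den Bergh
settled the analogous question for linearly reductive groups in prime
characteristic, by means of the following theorem
\cite[Theorem 4.2.1]{SVdB}.

\begin{theorem}\label{main}
Let $k$ be a field of characteristic $p>0$ with $[k:k^p]<\infty$. Let
$R$ be a ring of characteristic $p$ which is either
\begin{itemize}
\item[(A)] complete local Noetherian with residue field $k$, or
\item[(B)] $\mathbb N$-graded and finitely generated over $R_0=k$.
\end{itemize}
If $R$ is strongly F-regular and has finite F-representation type, then
its ring of differential operators $D(R)$ is simple.
\end{theorem}

The original proof follows an operator through the rings
$\End_R(R^{1/q})$, $q=p^e$, whose union is $D(R)$. The Krull--Schmidt
theorem describes the radical and the maximal ideals of these rings in
terms of block matrices. Nakayama's lemma and the simplicity of $R$ as a
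$D(R)$-module \cite{Smith} move the operator out of the radical. The
positivity of the multiplicity of every indecomposable summand in a high
Frobenius pushforward of every other then moves it out of each maximal
ideal. The only other proof known to us is that of \`Alvarez Montaner,
Hern\'andez, Jeffries, N\'u\~nez-Betancourt, Teixeira and Witt
\cite[\S6]{AHJNTW}. It treats graded algebras over perfect fields, and
obtains simplicity together with linear bounds in a Bernstein
filtration.

The proof below needs neither the tools of the first proof nor the
filtrations of the second. A non-zero ideal of $D(R)$ contains a
non-zero $c\in R$. Strong F-regularity gives an $R^q$-linear map
$\phi:R\to R^q$ with $\phi(c)=1$. Finite F-representation type gives
maps $\alpha_i:R\to R^q$ and $\beta_i:R^q\to R$, linear over a smaller
subring $R^Q$, with $\sum\beta_i\alpha_i=1$. Then
\begin{equation}\label{key}
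\sum_i(\beta_i\phi)\,c\,\alpha_i=1,
\end{equation}
so the ideal is all of $D(R)$.

\medskip

The ingredients are known. That a non-zero ideal of $D(R)$ meets $R$ is
in S.~P.~Smith \cite[p.~173]{SPSmith}; see also Bavula \cite{Bavula}.
The observation behind Lemma \ref{stable} occurs within the proof of
\cite[Proposition 3.3.1]{SVdB}. Closest in method is the work of
Quinlan-Gallego \cite[\S\S3--4]{QG}, who expresses finite
F-representation type through identities $\sum\beta_i\alpha_i=1$ of the
kind familiar from Morita theory, and applies them to Frobenius descent
and local cohomology. Our contribution is to combine these facts into
\eqref{key}. This also leads to two further results, which we have not
found in the literature: the ungraded Corollary \ref{summands} and the
converse in Theorem \ref{converse}.

\medskip

Section \ref{gen} fixes notation and reproves two standard lemmas.
Section \ref{frob} concerns the direct summands of $R^{1/q}$, and Section
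\ref{ops} applies them to differential operators. The whole proof of
Theorem \ref{main} is contained in Section \ref{gen} and
\S\S\ref{ffrt} and \ref{simple}. The remaining subsections serve only
the two further results.

\section{Generalities}\label{gen}

Throughout, $R$ is a non-zero reduced commutative Noetherian ring of
characteristic $p>0$ which is \emph{F-finite}, that is, module-finite
over its subring $R^p$ of $p$-th powers. The letters $q$ and $Q$ stand
for powers of $p$. Rings of type (A) or (B) are F-finite and have no
idempotents except $0$ and $1$. Reducedness costs nothing in Theorem
\ref{main}, since it is part of the definition of strong F-regularity.

For modules $M$ and $N$, we write $M\in\add N$ if $M$ is isomorphic to a
direct summand of some $N^{\oplus n}$. This relation is transitive. It
holds exactly when $\id_M=\sum_{i=1}^n\beta_i\alpha_i$ for some linear
maps $\alpha_i:M\to N$ and $\beta_i:N\to M$.

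\subsection{Differential operators}

For $r\in R$ and an additive map $\theta:R\to R$, put
$\ad(r)\theta=r\theta-\theta r$. The map $\theta$ is a \emph{differential
operator of order at most $n$} if
$\ad(r_0)\cdots\ad(r_n)\theta=0$ for all $r_0,\dots,r_n\in R$. These
operators form the ring $D(R)$. Those of order zero are the
multiplications by elements of $R$. We use the following standard
description \cite[1.4.9]{Yek}.

\begin{lemmas}\label{level}
$D(R)=\bigcup_q\End_{R^q}(R)$.
\end{lemmas}

\begin{proof}
The maps $\ad(r)$ commute with one another, and $\ad(r)^q=\ad(r^q)$. So
an operator of order less than $q$ is $R^q$-linear. Conversely, let
$x_1,\dots,x_n$ generate $R$ as an $R^q$-module. On $\End_{R^q}(R)$,
every $\ad(r)$ is an $R^q$-linear combination of the $\ad(x_i)$, and
$\ad(x_i)^q=0$. Hence any product of $nq$ maps $\ad(r)$ vanishes there.
\end{proof}

A perfect subfield $k$ of $R$ lies in every $R^q$. For such $k$, the ring
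$D_k(R)$ of $k$-linear differential operators is therefore all of $D(R)$.

\subsection{Strong F-regularity}

Let $R^{1/q}$ be the ring of $q$-th roots of elements of $R$. We call $R$
\emph{F-split} if $R^p\subset R$ splits over $R^p$. In that case each
inclusion in the chain
\begin{equation}\label{chain}
R\subset R^{1/p}\subset R^{1/p^2}\subset\cdots
\end{equation}
splits over $R$.

\begin{definitions}[\cite{HH}]
The ring $R$ is \emph{strongly F-regular} if, for each $c$ outside every
minimal prime, there are $q$ and an $R^q$-linear map $\phi:R\to R^q$ with
$\phi(c)=1$.
\end{definitions}

The next lemma is also standard. Its first assertion amounts to the fact
that a strongly F-regular ring with connected spectrum is a domain
\cite{HH}. We include a proof so that nothing has to be quoted.

\begin{lemmas}\label{split}
Let $R$ be strongly F-regular, with no idempotents except $0$ and $1$.
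Then a map $\phi$ as in the definition exists for every $c\ne0$, and $R$
is F-split.
\end{lemmas}

\begin{proof}
By prime avoidance, choose $b$ lying in exactly those minimal primes that
do not contain $c$. Then $bc=0$, and $b+c$ lies in no minimal prime. So
$\phi(b)+\phi(c)=1$ for some $R^q$-linear $\phi:R\to R^q$. Since
$c^q\phi(b)=\phi(c^qb)=0$ and $R$ is reduced, $c\phi(b)=0$. Applying
$\phi$ gives $\phi(c)\phi(b)=0$. Thus $\phi(b)$ is an idempotent that
kills $c$, so $\phi(b)=0$ and $\phi(c)=1$.

Fields are F-split. If $R$ is not a field, take $c$ to be a non-zero
non-unit, which forces $q>1$. Then $r\mapsto\phi(cr)$ restricts to a
splitting of $R^q\subset R^{q/p}$, and this extension is isomorphic to
$R^p\subset R$.
\end{proof}

\section{Direct summands under Frobenius}\label{frob}

\subsection{Finite F-representation type}\label{ffrt}

\begin{definitions}[{\cite[Definition 3.1.1]{SVdB}}]
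A ring $R$ of type (A) or (B) has \emph{finite F-representation type}
(FFRT) if there are finitely generated indecomposable modules
$M_1,\dots,M_s$ such that every $R^{1/q}$ is a finite direct sum of
copies of them. In case (B) the modules are $\mathbb Q$-graded, and
shifts of degree are allowed.
\end{definitions}

We may forget the gradings and the indecomposability, as in Yao's version
of the definition \cite{Yao}. The following lemma is our only use of
FFRT in the proof of Theorem \ref{main}.

\begin{lemmas}\label{stable}
If $R$ is F-split and has FFRT, then there is an $e$ such that
\begin{equation}\label{star}
R^{1/Q}\in\add R^{1/p^e}\qquad\text{for all }Q.
\end{equation}
\end{lemmas}

\begin{proof}
Discard any $M_i$ that is never used. Each remaining $M_i$ is a summand
of some term of \eqref{chain}, and hence of all later terms. For large
$e$, therefore, every $M_i$ is a summand of $R^{1/p^e}$, and so every
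finite direct sum of copies of the $M_i$ lies in $\add R^{1/p^e}$.
\end{proof}

\subsection{A weaker finiteness condition}

For an arbitrary $R$ as in Section \ref{gen}, let us say that $R$ has
\emph{weak FFRT} if there is a finitely generated module $N$ with
$R^{1/q}\in\add N$ for all $q$. Clearly FFRT implies this, with
$N=\bigoplus M_i$.

\begin{lemmas}\label{weak}
If $R$ is F-split and has weak FFRT, then \eqref{star} holds for some
$e$.
\end{lemmas}

\begin{proof}
Let $T_q\subset\End_R(N)$ be the $R$-submodule generated by the maps that
factor through $R^{1/q}$. Since \eqref{chain} splits, the $T_q$ increase
with $q$. As $\End_R(N)$ is a Noetherian $R$-module, some $T_{p^e}$
contains them all. Now fix $Q$, and write the identity of $R^{1/Q}$ as
$\sum g_ih_i$, with $h_i:R^{1/Q}\to N$ and $g_i:N\to R^{1/Q}$. Squaring
gives
\[
\id=\sum_{i,j}g_i(h_ig_j)h_j,\qquad h_ig_j\in T_Q\subset T_{p^e}.
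\]
So the identity of $R^{1/Q}$ is a sum of maps that factor through
$R^{1/p^e}$.
\end{proof}

\subsection{Direct summands of polynomial rings}

The next proposition is an ungraded form of
\cite[Proposition 3.1.6]{SVdB} for polynomial rings. The bound on the
degrees of generators comes from \cite[Lemma 3.1.5]{SVdB}, and the
estimate for coordinates is the one used for test ideals in \cite{BMS}.

\begin{propositions}\label{poly}
Let $k\subset K$ be a finite extension of F-finite fields, and let
$S=K[x_1,\dots,x_n]$. Let $R=k[y_1,\dots,y_m]\subset S$ be a subalgebra
admitting an $R$-linear retraction $\rho:S\to R$. Then $R$ is strongly
F-regular and has weak FFRT.
\end{propositions}

\begin{proof}
Let $\{b_j\}$ be the finite basis of $S$ over $S^q$ consisting of the
elements $\lambda x^u$, where $0\le u_i<q$ and $\lambda$ runs through a
basis of $K$ over $K^q$. Writing $s=\sum_j\sigma_j(s)^qb_j$ and comparing
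monomials, we find for the usual total degree that
\begin{equation}\label{deg}
\deg\sigma_j(s)\le(\deg s)/q.
\end{equation}

Let $0\ne c\in R$ and $q>\deg c$. By \eqref{deg}, some $\sigma_j(c)$ is a
non-zero constant. The map
$\phi(r)=\rho\bigl(\sigma_j(r)/\sigma_j(c)\bigr)^q$ is $R^q$-linear and
sends $c$ to $1$. So $R$ is strongly F-regular.

Next, we may assume each $y_i\ne0$. Put $a=\sum\deg y_i$, and let
$N\subset S$ be the $R$-submodule generated by the polynomials of degree
at most $a$. It is finitely generated because $[K:k]<\infty$. For any
$q$, the elements $\mu y^v$ with $\mu\in k$ and $0\le v_i<q$ generate $R$
over $R^q$, and they have degree at most $qa$. By \eqref{deg}, their
coordinates $\sigma_j(\mu y^v)$ lie in $N$. Hence
\[
R^{1/q}\subset\bigoplus_jN\,b_j^{1/q}\subset S^{1/q}.
\]
The $R$-linear retraction $s^{1/q}\mapsto\rho(s)^{1/q}$ restricts to the
middle term, so $R^{1/q}\in\add N$.
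\end{proof}

\section{Rings of differential operators}\label{ops}

\subsection{Simplicity}\label{simple}

\begin{proof}[Proof of Theorem \ref{main}]
Let $I$ be a non-zero two-sided ideal of $D(R)$.

\smallskip
\noindent\textbf{Step 1.} \emph{The ideal $I$ contains a non-zero element
of $R$.} Choose $0\ne c\in I$ of least order. For each $r\in R$, the
operator $rc-cr$ lies in $I$, and it would have smaller order if it were
non-zero. So $c$ is $R$-linear, that is, $c\in R$.

\smallskip
\noindent\textbf{Step 2.} \emph{The ideal $I$ contains $1$.} By Lemma
\ref{split}, $R$ is F-split and there is an $R^q$-linear map
$\phi:R\to R^q$ with $\phi(c)=1$. Take $e$ as in \eqref{star}, and put
$Q=p^eq$. The $Q$-th power map carries the rings
$R\subset R^{1/p^e}\subset R^{1/Q}$ isomorphically onto
$R^Q\subset R^q\subset R$. Thus \eqref{star} provides $R^Q$-linear maps
\[
\alpha_i:R\to R^q,\qquad\beta_i:R^q\to R,\qquad
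\sum_{i=1}^n\beta_i\alpha_i=\id_R.
\]
As maps from $R$ to $R$, both $\alpha_i$ and $\beta_i\phi$ are
$R^Q$-linear, so they belong to $D(R)$ by Lemma \ref{level}. For $r\in R$
we have $\alpha_i(r)\in R^q$, and hence
$\phi(c\,\alpha_i(r))=\alpha_i(r)\phi(c)=\alpha_i(r)$. Therefore
\[
1=\sum_{i=1}^n\beta_i\alpha_i=\sum_{i=1}^n(\beta_i\phi)\,c\,\alpha_i\in I.
\qedhere
\]
\end{proof}

\subsection{Applications and a converse}

The proof just given uses only Lemmas \ref{level} and \ref{split} and the
property \eqref{star}. With Lemma \ref{weak} in place of Lemma
\ref{stable}, it gives the following statement, which has no local or
graded hypothesis.

\begin{theorems}\label{general}
If $R$ is a strongly F-regular domain with weak FFRT, then $D(R)$ is
simple.\qed
\end{theorems}

Combining this with Proposition \ref{poly}, we obtain:

\begin{corollarys}\label{summands}
Let $k\subset K$ be a finite extension of F-finite fields. If a finitely
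generated $k$-subalgebra $R$ of $K[x_1,\dots,x_n]$ is a direct summand as
an $R$-module, then $D(R)$ is simple.\qed
\end{corollarys}

The graded case is \cite[Corollary 4.2.2]{SVdB}. We also recover
\cite[Theorem 1.3]{SVdB}, which says that $D_k(R)$ is simple when $k$ is
perfect and $R$ is a graded direct summand of $S=k[x_1,\dots,x_n]$.
Indeed, $D_k(R)=D(R)$, and $R$ is finitely generated by Hilbert's
argument: finitely many homogeneous elements of $R_+$ generate $R_+S$,
the retraction shows that they generate the ideal $R_+$, and so they
generate the $k$-algebra $R$.

Finally, an identity such as \eqref{key} can be read in the opposite
direction, as a statement about direct summands.

\begin{theorems}\label{converse}
Let $R$ be a domain such that $D(R)$ is simple.
\begin{enumerate}
\item $R$ has weak FFRT. If $R$ is of type \textup{(A)} or \textup{(B)},
it has FFRT.
\item If $R$ is F-split, it is strongly F-regular.
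\end{enumerate}
Hence for F-split domains the hypotheses of Theorems \ref{main} and
\ref{general} are necessary as well as sufficient.
\end{theorems}

\begin{proof}
(1) Since $R$ is a non-zero finitely generated torsion-free $R^p$-module,
there is a non-zero $R^p$-linear map $\pi:R\to R^p$. It lies in $D(R)$,
so $1=\sum\delta_i\pi\epsilon_i$ for some $\delta_i,\epsilon_i\in D(R)$.
Choose $Q=p^{e+1}$ so that all these operators are $R^Q$-linear. The maps
$\pi\epsilon_i:R\to R^p$ and $\delta_i|_{R^p}:R^p\to R$ show that
$R\in\add R^p$ as $R^Q$-modules, and hence as modules over $R^{p^{f+1}}$
for each $f\ge e$. Taking $p^{f+1}$-th roots,
\[
R^{1/p^{f+1}}\in\add R^{1/p^f}\qquad(f\ge e).
\]
So every $R^{1/q}$ lies in $\add N$, where
$N=\bigoplus_{f\le e}R^{1/p^f}$.

In case (A), the Krull--Schmidt theorem shows that each indecomposable
summand of $R^{1/q}$ is one of the finitely many indecomposable summands
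of $N$. In case (B), a linear map between finitely generated graded
modules is a finite sum of homogeneous maps. The degree zero part of
$\id=\sum\beta_i\alpha_i$ therefore exhibits $R^{1/q}$ as a graded
summand of a finite sum of shifts of $N$, and the graded Krull--Schmidt
theorem applies.

(2) The argument is that of \cite{Smith}. Given $c\ne0$, write
$1=\sum\delta_ic\,\epsilon_i$ in $D(R)$. The operator
$\theta(r)=\sum\delta_i(\epsilon_i(1)r)$ sends $c$ to $1$, and it is
$R^q$-linear for some $q$. Follow it by a splitting of $R^q\subset R$.
\end{proof}

\begin{examples}
Singh and Swanson \cite{SS} constructed a strongly F-regular graded
hypersurface $R$ with a local cohomology module $H^n_J(R)$ that has
infinitely many associated primes. Takagi and Takahashi
\cite[Corollary 3.3 and Remark 3.4]{TT} deduced that $R$ does not have
FFRT. By Theorem \ref{converse}, the ring $D(R)$ is not simple, although
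$R$ is a simple $D(R)$-module by \cite{Smith}.
\end{examples}

Smith and Van den Bergh conjectured that simplicity of the ring of
differential operators passes to direct summands
\cite[Conjecture 1.2]{SVdB}. Direct summands of F-finite regular domains
are strongly F-regular \cite{HH}. So by Theorems \ref{general} and
\ref{converse}, the conjecture for these rings, with $\mathbb F_p$ as
ground field, reduces to a question in which no operators appear.

\begin{questions}
If a subring $R$ of an F-finite regular domain is a direct summand as an
$R$-module, must $R$ have weak FFRT?
\end{questions}

\end{document}
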